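\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ch}{ch}

\title{Cobordism obstructions to fibering over spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which oriented cobordism classes contain the total space of a smooth fiber bundle over $S^k$. Our construction of such bundles meets two obstructions. The first lies in a homotopy group of a relative Thom spectrum, and the second is identified with the signature. By estimating the first, we show that in dimensions $n\geq 4k+12$ every class of signature zero fibers over $S^k$ after multiplication by a power of two that depends only on $k$. Rationally, the signature is the only obstruction for $n\geq 2k+8$. Both ranges are optimal up to an additive constant, and the power of two must grow with $k$.
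\end{abstract}

\section{Introduction}

A class in the oriented cobordism group $\Omega_n$ is said to \emph{fiber} over a closed oriented manifold $Y$ if it contains the total space of a smooth fiber bundle over $Y$ with closed oriented fibers. The problem of deciding which classes fiber over a sphere $S^k$, $k\geq 1$, goes back to Conner and Floyd \cite{CF}. One necessary condition is immediate. The total space is the union of two products of the fiber with a disk, so its signature $\sigma$ vanishes by Novikov additivity.

For $k\leq 4$, the problem was solved through the work of Burdick \cite{burdick}, Neumann \cite{neumann} and Kahn \cite{kahn}. Frenck and Reinhold ask for the rational answer for general $k$ in the appendix of \cite{frenck}. They show that the signature is the only rational obstruction when $k\leq 8$ and $n$ is large, and they obtain partial results for larger $k$. To our knowledge, no case with $k>8$ has been settled, even rationally and for large $n$. The surgery constructions of \cite{HSS}, \cite{KKR} and \cite{frenck} produce fiber homotopy trivial bundles. These cannot suffice, since for $k>4$ their Pontryagin number $p_1^{n/4}$ is zero.

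The stable tangent bundle of a bundle over $S^k$ reduces to dimension $n-k$, so the problem is related to that of finding $k$ independent vector fields. B\"okstedt, Dupont and Svane \cite{BDS}, refining work of Atiyah and Dupont \cite{AD}, study vector fields by means of the cofiber of a map of Thom spectra $MT(n-k)\to MT(n)$. A closed manifold defines an element of the $n$th homotopy group of this cofiber, and the element vanishes exactly when the vector fields exist up to Reinhart cobordism. The group is computed from the cohomology of the cofiber in a range of degrees whose length depends only on $k$. For small $k$, this allows them to express the top obstruction to the vector fields in terms of classical invariants such as the signature.

Our first obstruction to fibering is an analogue of their invariant. The classifying space $BSO(n-k)$ is replaced by a space $B$ that agrees up to dimension $\frac n2$ with a \emph{manifold} $F$ of dimension $n-k-1$. In Section~\ref{constr}, we define the corresponding invariant $\beta^B(M)$. If it vanishes, there remains a top obstruction to obtaining $[M]$ from a diffeomorphism of $F\times D^k$, and this turns out to be the signature. A reflection argument then converts the diffeomorphism into a bundle over $S^k$, at the cost of passing to a multiple of $[M]$.

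The main task is to choose $B$ so that $\beta^B(M)$ has small order. This is done in Section~\ref{cal}. It requires attaching handles to $F$ above its middle dimension, which is possible up to $2$-torsion of controlled exponent. In Section~\ref{limits}, we show that the hypotheses cannot be weakened by much.

The results are collected in the following theorem.

\begin{thm}\label{main}
Let $k\geq 1$ and let $M$ be a closed oriented $n$-manifold.
\begin{itemize}
\item[(i)] There is an integer $N_k$, depending only on $k$, such that for $n\geq 4k+12$ the class $2^{N_k}[M]$ fibers over $S^k$ if and only if $\sigma(M)=0$.
\item[(ii)] For $n\geq 2k+8$, some non-zero multiple of $[M]$ fibers over $S^k$ if and only if $\sigma(M)=0$.
\end{itemize}
When $\sigma(M)=0$, the multiples in (i) and (ii) can be chosen to fiber over every closed oriented manifold of dimension at most $k$.

If $n\geq 8$ is divisible by $4$, the conclusion of (ii) fails for $n<2k$, and that of (i) fails for $n\leq 4k-16$, whichever power of two is used. Moreover, $N_k\geq \lfloor \frac k2\rfloor-4$.
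\end{thm}

The theorem combines Theorems \ref{rational}, \ref{integral} and \ref{sharp} below. It does not determine the $2$-primary part of the answer, nor the odd-primary part for $n<4k+12$. For $n<\frac{3k}{2}$, only torsion classes fiber, see Remark~\ref{low}. For each $k$, the rational problem is thus solved outside the finitely many dimensions $\frac{3k}{2}\leq n<2k+8$.

\section{Construction of the obstructions}\label{constr}

The invariant $\beta^B$ is introduced in Section~\ref{spectrum}. In Section~\ref{twist}, we assign cobordism classes to diffeomorphisms, and in Section~\ref{top} we determine the top obstruction to realizing a given class in this way. Section~\ref{bundles} passes from diffeomorphisms to bundles.

The torsion of $\Omega_n$ has exponent two, and $\Omega_n$ is finite unless $4$ divides $n$, see \cite{stong}. We may therefore assume throughout that
\begin{equation*}
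n=4m=2q\geq 8.
\end{equation*}
All manifolds are smooth and oriented, and corners are smoothed without mention. We write $I=[0,1]$ and $J=[-1,1]$.

\subsection{A relative Thom spectrum}\label{spectrum}

Let $B$ be a space with an oriented stable vector bundle $\tau$ of virtual dimension zero. A \emph{$B$-manifold} is a manifold $N$ with a map $f:N\to B$ and an orientation preserving stable isomorphism $TN\cong f^*\tau$. Let $MT(B)$ be the Thom spectrum of $-\tau$. Then $\pi_n(MT(B))$ is the cobordism group of closed $n$-dimensional $B$-manifolds. For a map $B\to B'$ compatible with the bundles, let $MT(B',B)$ be the cofiber of $MT(B)\to MT(B')$. There is an exact sequence
\begin{equation}\label{les}
\pi_n(MT(B))\to \Omega_n\to \pi_n(MT(BSO,B)).
\end{equation}

\begin{defi}
For a closed $n$-manifold $M$, let $\beta^B(M)\in\pi_n(MT(BSO,B))$ be the image of $[M]$ in \eqref{les}.
\end{defi}

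Thus $\beta^B(M)=0$ if and only if $M$ is cobordant to a $B$-manifold. For $B=BSO(n-k)$, this is the version for ordinary cobordism of the invariant $\beta^k$ of \cite{BDS}. We shall use spaces of a different kind.

\begin{defi}
The space $B$ is \emph{$k$-admissible} if it is a CW complex of finite type and there is a compact simply connected $B$-manifold $F$ of dimension $n-k-1$, possibly with boundary, such that $F\to B$ is $q$-connected. We call $F$ a \emph{model} for $B$.
\end{defi}

\subsection{Twisting by a diffeomorphism}\label{twist}

For a compact manifold $P$, let $\Diff(P)$ be the group of orientation preserving diffeomorphisms that are the identity near $\partial P$. Suppose that $\dim P=n-1$ and that $P\times I$ is embedded, preserving orientations, in a closed $n$-manifold $X$. Given $\varphi\in\Diff(P)$, cut out $P\times I$ and glue it back using $\varphi$ on $P\times 1$ and the identity on the rest of the boundary. Call the result $X_\varphi$.

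\begin{lem}\label{tlem}
The class $t(\varphi)=[X_\varphi]-[X]$ does not depend on $X$, and it defines a homomorphism $t:\pi_0(\Diff(P))\to\Omega_n$. If $\rho$ is an orientation reversing diffeomorphism of $P$, then $t(\rho\varphi\rho^{-1})=-t(\varphi)$.
\end{lem}

\begin{proof}
Three compact manifolds with the same boundary satisfy
\begin{equation*}
[U\cup -V]+[V\cup -W]=[U\cup -W].
\end{equation*}
Hence $t(\varphi)$ is the class of the twisted double $(P\times I)\cup_\varphi -(P\times I)$. Additivity follows by twisting along two parallel copies of $P$. Finally, $\rho$ induces an orientation reversing diffeomorphism between the twisted doubles of $\varphi$ and $\rho\varphi\rho^{-1}$.
\end{proof}

Now let $N$ be compact of dimension $n-j-1$. A smooth family $(I^j,\partial I^j)\to(\Diff(N),\mathrm{id})$ defines a diffeomorphism $\varphi$ of $N\times I^j$. Applying $t$ gives a homomorphism
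\begin{equation*}
t_j:\pi_j(\Diff(N))\to\Omega_n.
\end{equation*}

\begin{lem}\label{fibers}
Every class in the image of $t_{k-1}$ fibers over every closed oriented manifold $Y$ of dimension at most $k$.
\end{lem}

\begin{proof}
After multiplying $Y$ by a sphere if necessary, we may assume $\dim Y=k$. Choose a cube $I^{k-1}\times I$ in $Y$ and let $X=DN\times Y$, where $DN$ is the double of $N$. Then $X$ bounds, so $t(\varphi)=[X_\varphi]$. The regluing of $N\times I^{k-1}\times I$ commutes with the projection to $Y$. Therefore $X_\varphi$ is a bundle over $Y$ with fiber $DN$.
\end{proof}

\subsection{The top obstruction}\label{top}

The twisted double in Lemma~\ref{tlem} is an open book with page $P$. Winkelnkemper \cite{wink} showed that the signature is the only obstruction to an open book decomposition of a simply connected manifold of high dimension. We need a version up to cobordism in which the page is prescribed. The proof is an instance of Kreck's modified surgery \cite{kreck}.

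\begin{thm}\label{topobs}
Let $B$ be $k$-admissible with model $F$. If $\beta^B(M)=0$ and $\sigma(M)=0$, then $[M]=t(\varphi)$ for some $\varphi\in\Diff(F\times D^k)$.
\end{thm}

\begin{proof}
We may assume that $M$ is a $B$-manifold. Put $P=F\times D^k$, and let $P_0$ and $P_1$ be the two ends of $P\times I$. By surgery below the middle dimension, \cite[Theorem 1.2]{wall}, the $B$-manifold $(P\times I)\sqcup M$ is cobordant relative to the boundary to a $B$-manifold $W$ such that $W\to B$ is $q$-connected. In particular, $W$ is simply connected.

The inclusions $P_\epsilon\to W$ induce isomorphisms on $\pi_i$ for $i<q$. By Lefschetz duality, $H_*(W,P_0)$ and $H_*(W,P_1)$ are therefore free and concentrated in degree $q$, and the intersection pairing between them is unimodular. Moreover, $\pi_q(W)$ maps onto $\pi_q(W,P_\epsilon)\cong H_q(W,P_\epsilon)$. Since $\pi_q(P_\epsilon)\to\pi_q(B)$ is surjective, so is the composition
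\begin{equation*}
K=\pi_{q+1}(B,W)\to\pi_q(W)\to H_q(W,P_\epsilon)
\end{equation*}
for $\epsilon=0,1$. The unimodular pairing pulls back to the symmetric intersection form $\lambda$ on $K$. It follows that both surjections have the radical of $\lambda$ as their kernel. Thus $\lambda$ descends to a unimodular symmetric form on $H_q(W,P_0)$.

This form is the top obstruction. It depends on the choice of $W$, but its signature does not. Indeed, $H_q(W)$ is generated by the images of $K$ and $H_q(P_0)$, and the latter lies in the radical of the intersection form. So the signature of $\lambda$ is
\begin{equation*}
\sigma(W)=\sigma(W\cup -(P\times I))=\sigma(M)=0.
\end{equation*}

Consequently, there are $x_1,\dots,x_g\in K$ with $\lambda(x_a,x_b)=0$ for all $a,b$ whose images form a basis of a direct summand of half rank in $H_q(W,P_0)$. Each $x_a$ is represented by a framed immersion of $S^q$. Since $q$ is even, its self-intersection number is $\frac12\lambda(x_a,x_a)=0$. By the Whitney trick, \cite[Theorem 5.2]{wall}, the $x_a$ are represented by disjoint framed embeddings. Surgery on these yields a simply connected $W'$ with $H_*(W',P_0)=0$.

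By the $h$-cobordism theorem, $W'\cong P\times I$ relative to $P_0\cup\partial P\times I$. Hence $W'\cup-(P\times I)$ is the twisted double of an element of $\Diff(P)$, and it is cobordant to $M$.
\end{proof}

\subsection{From diffeomorphisms to bundles}\label{bundles}

Let $C(N)$ be the space of concordances of a compact manifold $N$, i.e.\ diffeomorphisms of $N\times I$ that are the identity near $N\times 0\cup\partial N\times I$. We take them to be products near $N\times 1$. Restriction to $N\times1$ gives an exact sequence
\begin{equation}\label{gromoll}
\pi_{j+1}(\Diff(N))\xrightarrow{\partial}\pi_j(\Diff(N\times I))\to\pi_j(C(N)).
\end{equation}
Up to sign, $\partial$ turns one parameter of a family into the coordinate on $I$. Thus $t_j\circ\partial=\pm t_{j+1}$.

The stabilization map $\st:C(N)\to C(N\times J)$ is defined as follows. Choose a half disk in $J\times I$ centered at $(0,1)$. Apply the given concordance along each radius, with the end $N\times 1$ at the center, and extend by the identity. The resulting concordance commutes with the reflection of $J$.

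We need two known stability results.

\begin{thm}\label{stab}
Let $N$ be a compact $d$-manifold.
\begin{itemize}
\item[(i)] The map $\st$ is surjective on $\pi_j$ if $d\geq\max(2j+7,3j+4)$.
\item[(ii)] If $d\geq10$ and $N$ is obtained from $D^d$ by attaching handles of index at least $3$, then $\st$ is surjective on $\pi_j\otimes\Q$ for $0<j<d-4$.
\end{itemize}
\end{thm}

Part (i) is Igusa's theorem \cite{igusa}. Part (ii) is due to Krannich and Randal-Williams \cite{KRW} for $N=D^d$, and to Goodwillie, Krannich and Kupers \cite{GKK} in general. To recall the reduction, let $Q$ be the union of the handles. It has handle dimension $p\leq d-3$ relative to $Q\cap\partial N$. There is a fibration $C(D^d)\to C(N)\to CE(Q,N)$ over the space of concordance embeddings, and stabilization is $(2d-p-5)$-connected on the base by \cite[Theorem A]{GKK}.

Burghelea and Lashof \cite{BL} used an involution on concordance spaces to compare diffeomorphisms with block diffeomorphisms away from the prime $2$. The following is an elementary variant of this idea.

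\begin{prop}\label{lift}
Let $F$ be compact of dimension $n-k-1$ and let $\varphi\in\Diff(F\times D^k)$. Consider the maps
\begin{equation}\label{stmaps}
\st_*:\pi_j(C(F\times I^{k-2-j}))\to\pi_j(C(F\times I^{k-2-j}\times J)),\qquad 0\leq j\leq k-2.
\end{equation}
If they are surjective, then $2^{k-1}t(\varphi)$ lies in the image of $t_{k-1}:\pi_{k-1}(\Diff(F\times J))\to\Omega_n$. If their cokernels are torsion groups, then some non-zero multiple of $t(\varphi)$ does.
\end{prop}

\begin{proof}
Put $V_j=F\times J\times I^{k-1-j}$. Then $V_0\cong F\times D^k$ and $V_j=V_{j+1}\times I$. Let $\rho$ be the reflection of $J$. Conjugation by $\rho$ acts on the sequence \eqref{gromoll} for $N=V_{j+1}$. The groups in this sequence are abelian, also for $j=0$, because of the factor $J$.

Suppose that \eqref{stmaps} is surjective. Then $\rho$ acts trivially on $\pi_j(C(V_{j+1}))$. For $x\in\pi_j(\Diff(V_j))$, the element $x-\rho_*x$ therefore maps to zero in this group, so it equals $\partial x'$ for some $x'\in\pi_{j+1}(\Diff(V_{j+1}))$. By Lemma~\ref{tlem},
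\begin{equation*}
\pm t_{j+1}(x')=t_j(x)-t_j(\rho_*x)=2t_j(x).
\end{equation*}
Starting with $x=[\varphi]$ and repeating this $k-1$ times proves the first claim. If the cokernel of \eqref{stmaps} is torsion, the same argument applies to a non-zero multiple of $x$.
\end{proof}

\section{Estimates for the first obstruction}\label{cal}

We now look for $k$-admissible spaces for which $\beta^B(M)$ has finite order. In the rational case, quaternionic projective spaces suffice, as we show in Section~\ref{ratcase}. To control the order, we have to build the model one handle at a time. The embedding result needed for this is proved in Section~\ref{emb}, the model is constructed in Section~\ref{model}, and the homotopy of the relative Thom spectrum is estimated in Section~\ref{exponent}.

\subsection{The rational case}\label{ratcase}

\begin{thm}\label{rational}
If $n\geq 2k+8$ and $\sigma(M)=0$, then some non-zero multiple of $[M]$ fibers over every closed oriented manifold of dimension at most $k$.
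\end{thm}

\begin{proof}
Put $l=\lfloor\frac m2\rfloor\geq1$. The stable tangent bundle of $\HH P^l$ is $(l+1)\gamma-\mathrm{End}_{\HH}(\gamma)$, where $\gamma$ is the tautological bundle. So it extends to a stable bundle $\tau_0$ over $\HH P^m$. The stably fiber homotopy trivial bundles form a subgroup $L$ of finite index in $\widetilde{KO}(\HH P^m)$.

Let $\eta\in L$. The restriction of $-(\tau_0+\eta)$ is a vector bundle reduction of the Spivak fibration of $\HH P^l\times D^3$. By the $\pi$--$\pi$ theorem, \cite[Theorem 3.3]{wall}, there is a compact manifold $F_\eta$ and a homotopy equivalence
\begin{equation*}
(F_\eta,\partial F_\eta)\to(\HH P^l\times D^3,\HH P^l\times S^2)
\end{equation*}
pulling $\tau_0+\eta$ back to the stable tangent bundle. Both $F_\eta$ and its boundary are simply connected. Hence $F_\eta$ has a handle decomposition with one handle of each index $0,4,\dots,4l$.

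The Pontryagin character identifies $\widetilde{KO}(\HH P^m)\otimes\Q$ with $\widetilde H^*(\HH P^m;\Q)\cong\Q^m$. It takes $\tau_0+L$ to a translate of a lattice, which is Zariski dense. Its components generate $H^*(BSO;\Q)$ freely. Therefore no non-zero class in $H^n(BSO;\Q)$ vanishes on all the bundles $\tau_0+\eta$. We can thus choose a finite wedge $B$ of copies of $\HH P^m$, each carrying one of these bundles, such that $H_n(B;\Q)\to H_n(BSO;\Q)$ is surjective. By the Thom isomorphism, the first map in \eqref{les} is rationally surjective. So $\beta^B(M)$ has finite order.

Put $e=n-k-1$. Then $e\geq 2m+3\geq 4l+3$. Let $F$ be the boundary connected sum of the manifolds $F_\eta\times D^{e-4l-3}$ for the chosen $\eta$. The map $F\to B$ is equivalent to the inclusion of the $4l$-skeleton, which is $(4l+3)$-connected. As $4l+3>q$, the manifold $F$ is a model for $B$. By Theorem~\ref{topobs}, a non-zero multiple of $[M]$ has the form $t(\varphi)$ with $\varphi\in\Diff(F\times D^k)$.

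Finally, $e\geq k+7$. Hence the maps \eqref{stmaps} have torsion cokernels, by Theorem~\ref{stab} (i) for $j=0$ and by (ii) for $j>0$. The claim follows from Proposition~\ref{lift} and Lemma~\ref{fibers}.
\end{proof}

\begin{rem}
Over $S^k$, the fiber is $\partial(F\times D^2)$. This is spin, and for $k\geq3$ so is the total space. The class $([\HH P^2]-[\C P^2]^2)[\C P^2]^{m-2}$ has signature zero and non-zero $\hat A$-genus. We obtain bundles over $S^k$ with spin total space, non-zero $\hat A$-genus and fibers of any dimension $d\geq k+8$ such that $4$ divides $d+k$. Such bundles were first constructed in \cite{HSS}, for $d$ very large compared to $k$.
\end{rem}

\subsection{An embedding lemma}\label{emb}

Let $N$ be a simply connected $B$-manifold of dimension $e$, and let $3\leq i<e$. By \cite[Theorem 1.1]{wall}, an element $\alpha\in\pi_i(B,N)$ determines a regular homotopy class of framed immersions $S^{i-1}\to N$. Addition corresponds to connected sum. If the class contains an embedding, we say that $\alpha$ is \emph{embedded}. In this case, an $i$-handle can be attached to $N\times I$ along $N\times1$ in such a way that the $B$-structure extends and the core represents $\alpha$.

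We use the intersection invariants of Hatcher and Quinn \cite[\S2]{HQ}. For a map $f:Q\to N$, let $E(f)$ be the space of triples $(x,\omega,y)$, where $x,y\in Q$ and $\omega$ is a path from $f(x)$ to $f(y)$. Reversal of paths is an involution on $E(f)$. Suppose that $\dim Q=i-1$ and $2e>3i$, and put $w=2(i-1)-e$. The double points of a self-transverse immersion $f$ form a $w$-manifold, which defines an element
\begin{equation*}
\gamma(f)\in G(f)=\Omega_w^{\mathrm{fr}}(E(f)\times_{\Z/2}S^\infty;\zeta).
\end{equation*}
Here $G(f)$ is a framed bordism group twisted by a stable bundle $\zeta$ formed from $TQ$ and $TN$. For closed $Q$, the immersion $f$ is regularly homotopic to an embedding if $\gamma(f)=0$, see \cite[Theorem 2.3]{HQ}.

\begin{lem}\label{embed}
Let $V$ be a compact simply connected $B$-manifold and let $N=V\times I$ have dimension $e$. Assume $i\geq3$, $2e>3i$, and $w=2(i-1)-e\geq-1$. Then $2^{w+1}\alpha$ is embedded for every $\alpha\in\pi_i(B,N)$. The embedding may be chosen in any prescribed slab $V\times(a,b)$.
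\end{lem}

\begin{proof}
The last statement follows by compressing $I$, and the case $w=-1$ is general position. Let $w\geq0$, and represent $\alpha$ by a self-transverse framed immersion $f$ with image in a thin slab.

We first show that $2^{w+1}\gamma(f)=0$. Let $T$ be the endomorphism of $G(f)$ that replaces a manifold over $E(f)\times_{\Z/2}S^\infty$ by its canonical double cover. Let $f'$ be obtained by pushing $f$ slightly along the first vector of the framing. The manifold of ordered double points of $f$ is the transverse intersection of $f$ and $f'$. The class of this intersection in $\Omega^{\mathrm{fr}}_w(E(f);\zeta)$ is invariant under homotopies of $f'$. It is zero, because $f'$ can be moved into a different slab. Thus $T\gamma(f)=0$.

On the other hand, $T$ acts on the Atiyah--Hirzebruch spectral sequence for $G(f)$. On the $E^2$-term it is the homology transfer followed by the projection, that is, multiplication by $2$. So $T-2$ lowers the skeletal filtration, and $(T-2)^{w+1}=0$. Applying this to $\gamma(f)$ gives $2^{w+1}\gamma(f)=0$.

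Let $D\subseteq S^{i-1}$ be the complement of a small open disk that contains no preimage of a double point. The map $E(f|_D)\to E(f)$ is $(i-2)$-connected, and $w<i-2$. Hence $G(f|_D)\cong G(f)$, and we may regard $\gamma(f)$ as an element of $G(f|_D)$.

Place $2^{w+1}$ copies of $f$ in disjoint slabs, and join them by thin tubes attached outside $D$. Since $f$ has codimension at least two, the tubes can be chosen so that no new double points arise. The resulting immersion $g$ represents $2^{w+1}\alpha$. Each copy of $f$ gives an orientation preserving embedding $\iota:D\to S^{i-1}$ and a homotopy from $f|_D$ to $g\circ\iota$, and thereby a homomorphism $G(f|_D)\to G(g)$. The class $\gamma(g)$ is the sum of the images of $\gamma(f)$ under these homomorphisms. The space of such pairs of an embedding and a homotopy is connected, because $N$ is simply connected. So all the homomorphisms agree, and $\gamma(g)$ is the image of $2^{w+1}\gamma(f)=0$.
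\end{proof}

\subsection{A suitable model}\label{model}

For the remainder of Section~\ref{cal}, fix $k$ and assume $n\geq4k+12$, i.e.\ $q\geq2k+6$. Let $c$ be the largest even integer with $c\leq q-k-2$. Then
\begin{equation}\label{window}
c\geq4,\qquad q-c\leq k+3,\qquad q\leq 2c.
\end{equation}
We work over $BU$ with the underlying real bundle of the universal bundle.

The construction below is carried out once for each $n$. An abelian group occurring in it is called \emph{bounded} if it is killed by a power of two that depends only on $k$. Subquotients of bounded groups are bounded, and so are homology groups with bounded coefficients. An iterated extension of bounded groups is bounded if the number of terms is limited in terms of $k$.

\begin{lem}\label{hur}
Let $F$ be a compact simply connected $BU$-manifold and let $i\leq q+1$. Suppose that $H_j(BU,F)$ is zero for $j\leq c+1$ and bounded for $j<i$. Then $\pi_j(BU,F)$ is bounded for $j<i$, and the Hurewicz map $\pi_i(BU,F)\to H_i(BU,F)$ has bounded cokernel.
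\end{lem}

\begin{proof}
The homotopy fiber $\Psi$ of $F\to BU$ is $c$-connected. Consider the spectral sequences
\begin{align*}
H_a(BU;\widetilde H_{b-1}(\Psi))&\Longrightarrow H_{a+b}(BU,F),\\
\widetilde H_a(\Psi;\pi_b^s)&\Longrightarrow\pi^s_{a+b}(\Psi).
\end{align*}
By \eqref{window}, each of them has at most $k+3$ non-zero terms in any total degree that concerns us.

The first shows, by induction on $j$, that $\widetilde H_j(\Psi)$ is bounded for $j<i-1$. It also shows that the edge map $\widetilde H_{i-1}(\Psi)\to H_i(BU,F)$ has bounded cokernel. The second then shows that $\pi_j^s(\Psi)$ is bounded for $j<i-1$ and that $\pi^s_{i-1}(\Psi)\to\widetilde H_{i-1}(\Psi)$ has bounded cokernel. Finally, $\pi_j^s(\Psi)\cong\pi_j(\Psi)\cong\pi_{j+1}(BU,F)$ for $j\leq 2c$ by the Freudenthal theorem.
\end{proof}

\begin{prop}\label{handles}
For each even $i$ with $c\leq i\leq q$, there is a compact $BU$-manifold $F_i$ of dimension $e_i=i+q-k-1$ with the following properties.
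\begin{itemize}
\item[(i)] Up to homotopy over $BU$, it is obtained from the $c$-skeleton of $BU$ by attaching cells of even dimensions between $c+2$ and $i$.
\item[(ii)] The map $H_j(F_i)\to H_j(BU)$ is injective with bounded cokernel for $j\leq i$.
\end{itemize}
\end{prop}

\begin{proof}
We use the cell structure on $BU$ with only even-dimensional cells. Since $e_c\geq2c+1$, general position allows us to build $F_c$ with one handle for each cell of the $c$-skeleton.

Suppose that $F_{i-2}$ has been constructed. Then $H_j(BU,F_{i-2})$ is zero for $j\leq c+1$ and bounded for $j<i$, and $H_i(BU,F_{i-2})\cong H_i(BU)$. By Lemma~\ref{hur}, there are elements $\alpha_1,\dots,\alpha_r\in\pi_i(BU,F_{i-2})$ whose Hurewicz images are $2^s$ times a basis of $H_i(BU)$, where $s$ depends only on $k$.

Put $N=F_{i-2}\times I$. Its dimension is $e=e_i-1$, and
\begin{equation*}
2e-3i=2q-2k-4-i>0,\qquad w=2(i-1)-e=i-q+k.
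\end{equation*}
Since $c+2\leq i\leq q$, we have $-1\leq w\leq k$. By Lemma~\ref{embed}, the classes $2^{w+1}\alpha_a$ are embedded, and we may place the embeddings in disjoint slabs. Let $F_i$ be obtained from $N\times I$ by attaching the corresponding handles. It has dimension $e_i$, and $H_i(F_i)$ maps isomorphically onto $2^{s+w+1}H_i(BU)$. The induction has at most $\frac12(k+3)$ steps, so all the exponents are limited in terms of $k$.
\end{proof}

Put $F=F_q$. This is simply connected of dimension $n-k-1$. Let
\begin{equation}\label{MP}
F\to B\to BU
\end{equation}
be the Moore--Postnikov factorization in which the first map is $q$-connected and the fiber $\Phi$ of the second satisfies $\pi_j(\Phi)=0$ for $j\geq q$. Then $B$ is $k$-admissible with model $F$. For $j<q$, we have $\pi_j(\Phi)\cong\pi_{j+1}(BU,F)$. So $\Phi$ is $c$-connected, and its homotopy groups are finite and bounded by Lemma~\ref{hur} with $i=q+1$.

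\subsection{The exponent of the obstruction group}\label{exponent}

\begin{prop}\label{bounded}
For the space $B$ in \eqref{MP}, the group $\pi_n(MT(BU,B))$ is bounded.
\end{prop}

\begin{proof}
Filtering $BU$ by skeleta gives a spectral sequence
\begin{equation*}
H_a(BU;\pi^s_{b-1}(\Phi))\Longrightarrow\pi_{a+b}(MT(BU,B)),
\end{equation*}
where the stable homotopy groups are reduced. By the Freudenthal theorem, $\pi_j^s(\Phi)$ vanishes for $j\leq c$ and for $q\leq j\leq2c$. The number of $j<n$ with $\pi_j^s(\Phi)\neq0$ is therefore at most
\begin{equation*}
(q-c)+(n-2c)\leq3(k+3).
\end{equation*}
It remains to show that each of these groups is bounded. They are finite $2$-groups, so we may disregard the finitely many $n$ with $q<3k+6$. For the others, $n\leq3c+3$.

Since the homotopy of $\Phi$ lies in the stable range, $\Phi$ is the infinite loop space of a spectrum with the same homotopy groups. Let $u$ be the product of their exponents. This is a power of two that is limited in terms of $k$, and the power maps $[u]$ and $[2u]$ of $\Phi$ are null-homotopic.

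The stable self-maps of $\Phi_+$ form a ring under the convolution product $*$ defined by the diagonal and the multiplication. In this ring $[r]=(1+\Delta)^{*r}$, where $\Delta$ is the projection onto the summand $\Sigma^\infty\Phi$. The map $\Delta^{*3}$ factors through $\Sigma^\infty\Phi^{\wedge3}$, which is $(3c+2)$-connected. For $x\in\pi^s_j(\Phi)$ with $j<n$, this gives
\begin{equation*}
[r]_*x=rx+\binom r2y,\qquad y=(\Delta^{*2})_*x.
\end{equation*}
The left hand side vanishes for $r=u$ and for $r=2u$. Subtracting twice the first relation from the second yields $u^2y=0$. Multiplying the first by $2u$ then yields $2u^2x=0$.
\end{proof}

\begin{thm}\label{integral}
There is an integer $N_k$ such that if $n\geq4k+12$ and $\sigma(M)=0$, then $2^{N_k}[M]$ fibers over every closed oriented manifold of dimension at most $k$.
\end{thm}

\begin{proof}
Complex cobordism maps onto $\Omega_n$ modulo torsion, see \cite{stong}. Hence $2[M]$ lifts to $\pi_n(MT(BU))$. By Proposition~\ref{bounded}, there is an $s$ depending only on $k$ such that $2^s\beta^B(M)=0$. By Theorem~\ref{topobs}, $2^s[M]=t(\varphi)$ for some $\varphi\in\Diff(F\times D^k)$.

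Since $\dim F\geq3k+11$, the maps \eqref{stmaps} are surjective by Theorem~\ref{stab} (i). Proposition~\ref{lift} and Lemma~\ref{fibers} now give the claim with $N_k=s+k-1$.
\end{proof}

\section{Necessary conditions}\label{limits}

We finally consider obstructions that apply to every bundle over $S^k$. Those in Section~\ref{vf} come from the vector field problem. In Section~\ref{ranges}, we add one that is special to spheres and deduce the last part of Theorem~\ref{main}.

\subsection{Relation to the vector field problem}\label{vf}

Let $\pi:E\to S^k$ be a bundle with closed fibers of dimension $d=n-k$. Then $TE$ is stably isomorphic to the vertical tangent bundle. Hence the vector field obstruction $\beta^{BSO(d)}(E)$ vanishes, and
\begin{equation}\label{pont}
p_i(E)=0\quad\text{for }2i>d.
\end{equation}

There is also a divisibility condition of the kind familiar from \cite{AD}. Let $\hat L$ be the multiplicative class associated with $\frac{x/2}{\tanh(x/2)}$. The signature twisted by the tangent bundle is
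\begin{equation*}
\sigma_T(M)=2^{q}\langle\hat L(TM)\ch(TM\otimes\C),[M]\rangle.
\end{equation*}

\begin{lem}\label{div}
The integer $\sigma_T(E)$ is divisible by $2^{\lfloor k/2\rfloor}$.
\end{lem}

\begin{proof}
For $k=1$, there is nothing to prove. If $k\geq 3$ is odd, pull the bundle back along a degree one map $S^{k-1}\times S^1\to S^k$. This preserves the Pontryagin numbers and gives a bundle over $S^{k-1}$. So we may assume that $k$ is even.

By the index theorem for families \cite{AS}, the fiberwise signature operator twisted by $TE\otimes\C$ has an index in $K(S^k)$ with Chern character $2^{d/2}\pi_!(\hat L(TE)\ch(TE\otimes\C))$. The Chern character is integral on $S^k$, and $q=\frac d2+\frac k2$.
\end{proof}

\subsection{Optimality of the ranges}\label{ranges}

The space $E$ is covered by two open sets, each of which deforms into a fiber. Consequently, if two cohomology classes of $E$ restrict to zero on a fiber, then their product is zero.

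\begin{thm}\label{sharp}
Let $n=4m\geq8$.
\begin{itemize}
\item[(i)] If $n<2k$, there is a class of signature zero in $\Omega_n$ of which no non-zero multiple fibers over $S^k$.
\item[(ii)] If $n\leq4k-16$, there is a class of signature zero of which no multiple prime to $3$ fibers over $S^k$.
\item[(iii)] There is a class $z$ of signature zero such that $rz$ can fiber over $S^k$ only if $2^{\lfloor k/2\rfloor}$ divides $16r$.
\end{itemize}
\end{thm}

\begin{proof}
For (i), note that $d<2m$, so $p_m[E]=0$ by \eqref{pont}. On the class $[\C P^{2m}]-[\C P^2]^m$, the number $p_m$ takes the value $\binom{2m+1}{m}-3^m$. This is positive for $m\geq2$.

For (ii), consider the mod $3$ Wu classes $v_j$ of degree $4j$. On a closed manifold they are characterized by $\mathcal P^jx=v_jx$ in the top dimension. They are stable characteristic classes, and the total class $v=\sum v_j$ is multiplicative. Since $\mathcal P^jx=0$ when $\deg x<2j$, the class $v_j$ vanishes on a closed $d$-manifold when $6j>d$.

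Put $a=\lfloor\frac m2\rfloor$ and $b=m-a$. The hypothesis gives $d\leq3m-4<6a$. So $v_a(E)$ and $v_b(E)$ vanish on the fibers, and $v_av_b[E]=0$. On the other hand, if $y$ and $x$ denote the standard generators of degree $4$ and $2$, then
\begin{equation*}
v(\C P^2)=1,\qquad v(\HH P^2)=1\pm y,\qquad v(\C P^6)=1+x^2+x^4.
\end{equation*}
Let $M=(\HH P^2)^a$ for $m$ even and $M=(\HH P^2)^{a-1}\times\C P^6$ for $m$ odd. Then $[M]-[\C P^2]^m$ has signature zero, and its number $v_av_b$ is non-zero mod $3$.

For (iii), rescaling the formal roots by $2$ and substituting $h=\tanh x$ gives
\begin{equation*}
\sigma_T(\C P^{2j})=(2j+1)\operatorname*{Res}_{h=0}\frac{2(1+h^2)}{h^{2j+1}(1-h^2)^2}-2=8j(j+1).
\end{equation*}
Moreover, $\sigma_T(M\times M')=\sigma_T(M)\sigma(M')+\sigma(M)\sigma_T(M')$. Hence the class
\begin{equation*}
z=([\C P^4]-[\C P^2]^2)[\C P^2]^{m-2}
\end{equation*}
has $\sigma(z)=0$ and $\sigma_T(z)=48-32=16$. The claim follows from Lemma~\ref{div}.
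\end{proof}

\begin{rem}\label{low}
If $n<\frac{3k}2$, then all Pontryagin numbers of $E$ vanish, as observed by Wiemeler \cite{wiemeler}. Indeed, $n>3d$ in this case, and by \eqref{pont} only Pontryagin classes of degree at most $2d$ occur. A monomial of degree $n$ in these is a product of two monomials of degree greater than $d$, and both vanish on the fibers.
\end{rem}

\end{document}
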